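# Uniform homeomorphism of separable Banach spaces is a complete analytic equivalence relation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every analytic equivalence relation is Borel reducible to uniform homeomorphism between separable Banach spaces. This solves a problem of Ferenczi, Louveau and Rosendal. The same construction shows that coarse equivalence and uniform homeomorphism of unit spheres are complete analytic equivalence relations, and that coarse and uniform embeddability are complete analytic quasi-orders. All these relations are also invariantly universal, already on reflexive spaces with an unconditional basis.

## 1. Introduction

Banach spaces are real, and $\mathrm{SB}$ denotes the standard Borel space of closed subspaces of $C[0,1]$. An analytic equivalence relation (or quasi-order) is *complete* if every analytic equivalence relation (or quasi-order) is Borel reducible to it.

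For a map $f$ between metric spaces, put
$$\omega_f(t)=\sup\{d(fx,fy):d(x,y)\le t\},\qquad \rho_f(t)=\inf\{d(fx,fy):d(x,y)\ge t\}.$$
The map is a *uniform embedding* if $\omega_f(t)\to0$ as $t\to0$ and $\rho_f(t)>0$ for all $t>0$. It is a *coarse embedding* if $\omega_f$ is finite and $\rho_f(t)\to\infty$ as $t\to\infty$.

### Previous results

Building on Louveau and Rosendal [LR], Ferenczi, Louveau and Rosendal [FLR] proved that isomorphism and Lipschitz isomorphism of separable Banach spaces are complete. They proved the same for uniform homeomorphism of complete separable *metric* spaces. They asked for the complexity of uniform homeomorphism of separable *Banach* spaces [FLR, Problem 23].

The best previous lower bound that I know is due to Gao, Jackson and Sarı [GJS]: the complete $K_\sigma$ equivalence relation $\ell_\infty$ reduces to uniform homeomorphism. They also showed that the local structure of Banach spaces can give no more, and proposed the reducibility of the Borel relation $E_0^\omega$ as the next test.

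The invariant used in [FLR] is the set of $p$ for which a space contains $\ell_p$. Uniform homeomorphisms do not preserve it. By Ribe [Ri] and Aharoni–Lindenstrauss [AL], if $p_n\to p$, then $(\sum\ell_{p_n})_2$ is uniformly homeomorphic to $\ell_p\oplus(\sum\ell_{p_n})_2$. We need an invariant that distinguishes an object from its approximations.

### New results

**Theorem A.** *Let $R$ be an analytic quasi-order on $2^{\mathbb N}$. There is a Borel map $x\mapsto Y_x\in\mathrm{SB}$, whose values are reflexive spaces with unconditional bases, such that:*

1. *If $xRy$, then $Y_x$ is isomorphic to a complemented subspace of $Y_y$.*
2. *If $xRy$ and $yRx$, then $Y_x$ and $Y_y$ are isomorphic.*
3. *If $xRy$ fails, then $Y_x$ does not coarsely embed into $Y_y$, and the unit sphere of $Y_x$ does not uniformly embed into $Y_y$.*
4. *The $Y_x$ are pairwise non-isometric. The set $\mathcal C_R\subseteq\mathrm{SB}$ of all their isometric copies is Borel, as is the map sending each copy of $Y_x$ to $x$.*

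**Corollary B.** *The following are complete analytic equivalence relations on $\mathrm{SB}$:*

- *uniform homeomorphism;*
- *coarse equivalence;*
- *uniform homeomorphism of unit spheres, and of unit balls;*
- *uniform bi-embeddability, and coarse bi-embeddability.*

*Uniform, coarse and coarse Lipschitz embeddability are complete analytic quasi-orders. Moreover, each of these relations is invariantly universal: every analytic equivalence relation (respectively, quasi-order) is Borel bireducible with its restriction to a Borel class closed under isometry.*

*Proof from Theorem A.* Each relation is witnessed by maps on countable dense sets satisfying countably many inequalities. Uniform maps extend by continuity, and coarse maps extend by passing to nearby points. Hence the relations are analytic. By (1)–(3), $x\mapsto Y_x$ reduces $R$ to each listed quasi-order and $R\cap R^{-1}$ to each listed equivalence relation. Part (4) gives the reverse reduction on $\mathcal C_R$. ∎

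### Method

We follow the scheme of Friedman and Motto Ros [FMR]. They code a quasi-order injectively by the normal trees of [LR], attach markers that morphisms must respect, and make the resulting structures rigid, so that their copies form a Borel set.

The main new ingredient is a system of markers that uniform and coarse maps must respect. We use Hamming cubes of widely separated dimensions at two levels. Inner cubes record the labels of nodes. An outer cube forces nodes with the correct labels to lie on an infinite branch of the target tree.

## 2. Trees

Let $\mathbb N=\{0,1,\dots\}$ and $[d]=\{1,\dots,d\}$. Unless otherwise stated, a *tree* is a nonempty set of pairs $(u,s)\in2^{<\mathbb N}\times\mathbb N^{<\mathbb N}$ with $|u|=|s|$, closed under initial segments. Put
$$\operatorname{proj}(T)=\{\alpha\in2^{\mathbb N}:\exists\beta\in\mathbb N^{\mathbb N}\ \forall n\ (\alpha|_n,\beta|_n)\in T\}.$$
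Write $S\le T$ if there is $\beta\in\mathbb N^{\mathbb N}$ such that $(u,s)\in S$ implies $(u,s+\beta|_{|s|})\in T$. Addition is coordinatewise.

**Lemma 1** ([LR], [FMR]). *For every analytic quasi-order $R$ on $2^{\mathbb N}$ there is a continuous injection $x\mapsto S^x$ into the space of trees such that $\operatorname{proj}(S^x)=\{\alpha:\alpha Rx\}$, and $xRy$ implies $S^x\le S^y$.*

*Proof.* By [LR, Theorem 2.4], there is a tree $\Theta$ on $2\times2\times\mathbb N$ with the following properties:

- $xRy$ if and only if some $\beta$ satisfies $(x|_n,y|_n,\beta|_n)\in\Theta$ for all $n$;
- $\Theta$ is closed under increasing the entries of the third coordinate;
- $(u,u,s)\in\Theta$ whenever $|u|=|s|$;
- $(u,v,s),(v,w,t)\in\Theta$ implies $(u,w,s+t)\in\Theta$.

Delete the triples $(u,v,s)$ with $u\ne v$ and $s(0)=0$. The result is still a tree with these properties. Put $S^x=\{(u,s):(u,x|_{|u|},s)\in\Theta\}$. The first and last properties give the two assertions. The map is injective because $(u,0^{|u|})\in S^x$ exactly when $u\subset x$. ∎

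## 3. The spaces $X_T$

Let $Z$ be the dual of Johnson's modified Tsirelson space ([Jo]; see also [CS]). We use only the following facts. The space $Z$ is reflexive, it has a normalized 1-unconditional basis $(t_j)_{j\ge1}$, and
$$\|z_1+\dots+z_d\|_Z\le2\max_i\|z_i\|_Z\tag{3.1}$$
whenever $z_1,\dots,z_d$ have pairwise disjoint supports contained in $\{j:j>d\}$.

Define $p_1=2$, $k_l=p_l^{4p_l}$ and $p_{l+1}=3^{k_1+\dots+k_l}$. Then
$$p_l\ge2^l,\qquad k_l^{1/p_l}=p_l^4,\qquad p_l>2^{k_1+\dots+k_{l-1}}>k_1+\dots+k_{l-1}.\tag{3.2}$$
Fix an injection $\lambda$ from $2^{<\mathbb N}$ into the **odd** positive integers.

Let $T$ be a tree. Its set of *vertices* is $V_T=\mathbb N\times T$, ordered as infinitely many incomparable copies of $T$:
$$(c,u,s)\preceq(c',u',s')\iff c=c',\ u\subseteq u',\ s\subseteq s'.$$
The *label* of $v=(c,u,s)$ is $\lambda(v)=\lambda(u)$. The set of *coordinates* is
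$$\Gamma_T=\{(v,j,h):v\in V_T,\ j\in[k_{\lambda(v)}],\ h\in\mathbb N\}.$$
For $y:\Gamma_T\to\mathbb R$, a coordinate $\gamma$, and a vertex $v$ with label $b$, put
$$|y|_\gamma=|y(\gamma)|,\qquad |y|_v=\Big(\sum_{j=1}^{k_b}\sup_h|y(v,j,h)|^{p_b}\Big)^{1/p_b}.$$

For $l\ge1$ define a family $\mathcal B_l$ as follows.

- If $l$ is odd, $\mathcal B_l$ consists of all subsets of $V_T\cup\Gamma_T$ of size at most $k_l$.
- If $l$ is even, $\mathcal B_l$ consists of all chains in $V_T$ of size at most $k_l$.

Put
$$\sigma_l(y)=2^{-l}\sup_{B\in\mathcal B_l}\Big(\sum_{\tau\in B}|y|_\tau^{p_l}\Big)^{1/p_l},\qquad \|y\|=\Big\|\sum_{l\ge1}\sigma_l(y)\,t_{p_l}\Big\|_Z.$$
The unit vectors satisfy $\sigma_l(e_\gamma)\le2^{1-l}$ and $\frac12\le\|e_\gamma\|\le2$. Let $X_T$ be the completion of $c_{00}(\Gamma_T)$ in this norm. All the seminorms above are monotone in the absolute values of the coordinates. In particular, $(e_\gamma)$ is a 1-unconditional basis. Also $\sigma_l\le\|\cdot\|$ for every $l$.

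**Lemma 2.** *If $S\le T$, then $X_S$ is isometric to a complemented subspace of $X_T$. If also $T\le S$, then $X_S$ and $X_T$ are isomorphic.*

*Proof.* The map $(c,u,s)\mapsto(c,u,s+\beta|_{|s|})$ is a label-preserving order embedding of $V_S$ into $V_T$. The induced map of basis vectors preserves each $\sigma_l$. Its range is spanned by basis vectors and is therefore complemented.

Splitting the vertices according to the parity of $c$ shows that every $X_T$ is isomorphic to its square. Pełczyński's decomposition argument now gives $X_S\simeq X_S\oplus X_T\simeq X_T$ when $S\le T\le S$. ∎

**Lemma 3.** *For all $K,\eta>0$ there is $J$ such that, whenever $\|y\|\le K$, fewer than $J$ elements $\tau\in V_T\cup\Gamma_T$ satisfy $|y|_\tau>\eta$.*

*Proof.* Choose an odd $l$ with $2^{-l}p_l^4\eta>K$, and let $J=k_l$. If there were $k_l$ such elements, then $\sigma_l(y)>K$. ∎

A *disjoint family* will mean a family $(y_i)$ of finitely supported vectors with pairwise disjoint supports. We write $y_A=\sum_{i\in A}y_i$. The next two lemmas say that, at any scale other than its own, a seminorm is almost attained on a small subfamily.

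**Lemma 4.** *Let $\Lambda$ be a finite set of positive integers, let $\Omega=\bigsqcup_{l\in\Lambda}\Omega_l$ with $|\Omega_l|=k_l$, and let $(y_i)_{i\in\Omega}$ be a disjoint family in $X_T$. Let $\tau$ be a coordinate, or a vertex whose label is not in $\Lambda$. Then there is $A\subseteq\Omega$ such that*
$$|A\cap\Omega_l|\le p_l\quad(l\in\Lambda),\qquad |y_\Omega|_\tau\le3|y_A|_\tau.$$

*Proof.* For a coordinate, one index suffices. Let $\tau$ be a vertex with label $b$. Put $\Omega^-=\bigcup_{l<b}\Omega_l$ and $\Omega^+=\bigcup_{l>b}\Omega_l$.

By disjointness, $|y_{\Omega^-}|_\tau^{p_b}\le\sum_{i\in\Omega^-}|y_i|_\tau^{p_b}$. Since $|\Omega^-|\le p_b\le 2^{p_b}$, there is $A^-\subseteq\Omega^-$ with at most one element such that $|y_{\Omega^-}|_\tau\le2|y_{A^-}|_\tau$.

Each of the $k_b$ suprema defining $|y_{\Omega^+}|_\tau$ is attained at a single coordinate. Hence $|y_{\Omega^+}|_\tau=|y_{A^+}|_\tau$ for some $A^+\subseteq\Omega^+$ with $|A^+|\le k_b$. Since $k_b\le p_l$ for $l>b$, the set $A=A^-\cup A^+$ works. ∎

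For even $m$, put
$$N_m(y)=\Big\|\sum_{l\ne m}\sigma_l(y)t_{p_l}\Big\|_Z,$$
so that $N_m(y)\le\|y\|\le N_m(y)+\sigma_m(y)$.

**Lemma 5.** *Let $m$ be even, $r=k_m$, and let $(y_i)_{i\in[r]}$ be a disjoint family in $X_T$. Then*
$$N_m(y_{[r]})\le15\max_{|A|\le p_m^2}\|y_A\|.$$

*Proof.* Write $y=y_{[r]}$, and let $\kappa$ be the maximum on the right. No label equals $m$. So Lemma 4 gives, for every $\tau$, a set $A_\tau\subseteq[r]$ with
$$|A_\tau|\le p_m,\qquad |y|_\tau\le3|y_{A_\tau}|_\tau.\tag{3.3}$$

For each $l<m$, choose $B_l\in\mathcal B_l$ attaining $\sigma_l(y)$. Let $A$ be the union of the $A_\tau$ over $\tau\in\bigcup_{l<m}B_l$. By (3.2), $|A|\le p_m^2$. Also $\sigma_l(y)\le3\sigma_l(y_A)$ for all $l<m$. Thus
$$\Big\|\sum_{l<m}\sigma_l(y)t_{p_l}\Big\|_Z\le3\kappa.$$

Now let $l>m$. Grouping the elements $\tau$ of any $B\in\mathcal B_l$ according to $A_\tau$ gives
$$\sigma_l(y)^{p_l}\le3^{p_l}\sum_{|A|\le p_m}\sigma_l(y_A)^{p_l}.$$
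There are at most $2^r<p_l$ summands. Hence $\sigma_l(y)\le6\sigma_l(y_{A(l)})$ for some $A(l)$ of size at most $p_m$.

The vectors $z_A=\sum_{l>m,\ A(l)=A}\sigma_l(y_A)t_{p_l}$ have norm at most $\kappa$. There are at most $2^r$ of them, and their supports are disjoint and lie beyond $2^r$. By (3.1),
$$\Big\|\sum_{l>m}\sigma_l(y)t_{p_l}\Big\|_Z\le6\Big\|\sum_Az_A\Big\|_Z\le12\kappa.\qquad∎$$

**Lemma 6.** *The space $X_T$ is reflexive.*

*Proof.* By James's theorems [Ja], it suffices to show that the unconditional basis is boundedly complete and has no normalized block sequence equivalent to the basis of $\ell_1$.

Suppose that all finite restrictions of $y:\Gamma_T\to\mathbb R$ have norm at most $K$. The numbers $|y|_\tau$ and $\sigma_l(y)$ are the suprema of their values on these restrictions. Hence the conclusion of Lemma 3 holds for $y$. Moreover, $\sum_l\sigma_l(y)t_{p_l}$ has bounded partial sums, so it converges in the reflexive space $Z$.

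Enumerate $\Gamma_T$, and let $y^{(n)}$ be $y$ with its first $n$ coordinates deleted. By Lemma 3, $\|y^{(n)}\|_\infty\to0$. Therefore $|y^{(n)}|_\tau\to0$ for each $\tau$. This convergence is uniform in $\tau$, because $|y^{(n)}|_\tau\le|y|_\tau$ and $(|y|_\tau)_\tau$ vanishes at infinity. Thus $\sigma_l(y^{(n)})\to0$ for each $l$. Since $\sigma_l(y^{(n)})\le\sigma_l(y)$, we get $\|\sum_l\sigma_l(y^{(n)})t_{p_l}\|_Z\to0$. So the expansion of $y$ converges, and the basis is boundedly complete.

Next, let $m$ be even, and let $y$ be the sum of a normalized disjoint family $y_1,\dots,y_{k_m}$. By (3.3), $|y|_\tau\le3p_m\max_i|y_i|_\tau$ for every $\tau$. Hence
$$\sigma_m(y)\le3p_m\Big(\sum_i\sigma_m(y_i)^{p_m}\Big)^{1/p_m}\le3p_m^5.$$
With Lemma 5, this gives $\|y\|\le15p_m^2+3p_m^5=o(k_m)$. This excludes $\ell_1$ block sequences. ∎

## 4. A concentration lemma

The following lemma is a version of the weak-limit decomposition used by Kalton–Randrianarivony [KR] and Baudier–Lancien–Schlumprecht [BLS].

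Let $I_1,\dots,I_d$ be sets carrying ultrafilters. We write $\lim_a=\lim_{a_1}\cdots\lim_{a_d}$ for the iterated limit, which is the limit along the product ultrafilter. For a Banach-space-valued map $f$ on $\prod I_i$ and $A\subseteq[d]$, put
$$\operatorname{osc}_Af=\sup\{\|f(a)-f(a')\|:a_i=a_i'\text{ for all }i\notin A\}.$$

**Lemma 7.** *Let $Y$ have a 1-unconditional basis, let $q\le\|\cdot\|$ be a seminorm on $Y$, and let $\mathcal A$ be a nonempty family of subsets of $[d]$. Suppose that every disjoint family $(y_i)_{i\in[d]}$ satisfies*
$$q(y_{[d]})\le C\max_{A\in\mathcal A}\|y_A\|.$$
*Let $f:\prod I_i\to Y$ have relatively weakly compact range, and let $\bar f$ be its iterated weak limit. Then*
$$\lim_a q(f(a)-\bar f)\le C\max_{A\in\mathcal A}\operatorname{osc}_Af.$$

*Proof.* Call a sequence $(h_i)$ of bounded maps a *difference sequence* if $h_i$ depends only on $a_1,\dots,a_i$ and has weak limit $0$ in $a_i$ when the earlier variables are fixed.

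Given such a sequence and $\eta>0$, choose finite sets of basis indices $\emptyset=D_0\subseteq D_1\subseteq\cdots$, with $D_i$ depending only on $a_1,\dots,a_i$, such that $h_i$ is within $\eta$ of its restriction to $D_i$. Let $g_i$ be the restriction of $h_i$ to $D_i\setminus D_{i-1}$. For each $a$, the $g_i(a)$ form a disjoint family. The restriction of $h_i$ to $D_{i-1}$ tends to $0$ in norm in the variable $a_i$, so $\lim_a\|h_i-g_i\|\le\eta$.

Apply the hypothesis and unconditionality to $(g_i)$, and let $\eta\to0$. Since ultrafilter limits commute with finite maxima, we obtain
$$\lim_a q(h_{[d]})\le C\max_{A\in\mathcal A}\lim_a\|h_A\|,\tag{4.1}$$
$$\lim_a\|h_A\|\le\lim_a\Big\|\sum_ih_i\Big\|.\tag{4.2}$$
Here (4.2) holds for difference sequences of any length and all sets $A$ of indices.

Put $f_d=f$, and let $f_{i-1}$ be the weak limit of $f_i$ in $a_i$. Then $h_i=f_i-f_{i-1}$ is a difference sequence with sum $f-\bar f$. By (4.1), it remains to show that $\lim_a\|h_A\|\le\operatorname{osc}_Af$.

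For each $i\in A$, insert a new variable $a_i'$ directly after $a_i$, with the same ultrafilter. For $i\notin A$, put $a_i'=a_i$. List the following terms in increasing order of $i$:

- the two terms $h_i(a)$ and $-h_i(a')$, if $i\in A$;
- the single term $h_i(a)-h_i(a')$, if $i\notin A$.

They form a difference sequence in the enlarged list of variables. Their sum is $f(a)-f(a')$, and $h_A(a)$ is a subsum. Now apply (4.2). ∎

## 5. Nonlinear maps detect branches

**Theorem 8.** *Suppose $\operatorname{proj}(S)\not\subseteq\operatorname{proj}(T)$. Then every map $f$ from the unit sphere of $X_S$ into $X_T$ satisfies*
$$\rho_f(1)\le48\,\omega_f(\varepsilon)\qquad\text{for every }\varepsilon>0.$$
*Consequently, the unit sphere of $X_S$ does not uniformly embed into $X_T$, and $X_S$ does not coarsely embed into $X_T$.*

*Proof.* The first consequence follows by letting $\varepsilon\to0$. For the second, given $g:X_S\to X_T$, apply the inequality to $x\mapsto g(tx)$ with $\varepsilon=1/t$. This gives $\rho_g(t)\le48\,\omega_g(1)$ for all $t>0$.

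To prove the inequality, it suffices by scaling to assume $\omega_f(\varepsilon)\le1$ and show $\rho_f(1)\le48$.

**Step 1: the test set.** Choose $\alpha\in\operatorname{proj}(S)\setminus\operatorname{proj}(T)$, and choose $\beta$ with $(\alpha|_\nu,\beta|_\nu)\in S$ for all $\nu$. The vertices $v_\nu=(0,\alpha|_\nu,\beta|_\nu)$ form a chain in $V_S$. Their labels $\lambda_\nu=\lambda(\alpha|_\nu)$ are distinct.

Fix an even $m$ with $8/p_m\le\varepsilon$, and put $r=k_m$. Choose pairwise disjoint infinite sets $I_1,\dots,I_r\subseteq\{\nu:\lambda_\nu>m\}$.

For $l=\lambda_\nu$ and $\zeta\in\mathbb N^{k_l}$, define
$$z(\nu,\zeta)=p_l^{-4}\sum_{j=1}^{k_l}e_{(v_\nu,j,\zeta(j))}.$$
Then $|z(\nu,\zeta)|_{v_\nu}=1$. For every $b\ge1$, (3.2) gives
$$2^b\sigma_b(z(\nu,\zeta))\le1+p_l^{-4}\min(k_b,k_l)^{1/p_b}\le2.$$
Hence $\|z(\nu,\zeta)\|\le2$.

Let $M$ be the set of pairs $(n,\xi)$, where $n=(n_1,\dots,n_r)\in\prod I_i$ and $\xi=(\xi_1,\dots,\xi_r)$ with $\xi_i\in\mathbb N^{k_{l_i}}$. Here and below, $l_i=\lambda_{n_i}$. Put
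$$w(n,\xi)=\sum_{i=1}^rz(n_i,\xi_i),\qquad x(n,\xi)=\frac{w(n,\xi)}{\|w(n,\xi)\|}.$$
The vertices $v_{n_i}$ form a chain of size $k_m$. So $\|w\|\ge\sigma_m(w)=2^{-m}p_m^4\ge p_m^3$. For two points $(n,\xi),(n',\xi')$ of $M$, the corresponding vectors therefore satisfy $\|x-x'\|\le2p_m^{-3}\|w-w'\|$. We record three facts.

**(a)** If $(n_i,\xi_i)\ne(n_i',\xi_i')$ for at most $p_m^2$ indices $i$, then $\|x-x'\|\le\varepsilon$. Indeed, $\|w-w'\|\le4p_m^2$.

**(b)** If $n=n'$ and each $\xi_i$ differs from $\xi_i'$ in at most $rp_{l_i}$ entries, then $\|x-x'\|\le\varepsilon$. Indeed, $p_{l_i}>r$, so $\|w-w'\|\le\sum_i4rp_{l_i}^{-3}\le4$.

**(c)** If $n=n'$ and $\xi,\xi'$ differ in every entry, then $\|x-x'\|\ge1$. Indeed, $x$ and $x'$ are disjointly supported unit vectors.

Put $F=f\circ x:M\to X_T$. A change of type (a) or (b) moves $F$ by at most $1$. In particular, $F$ is bounded.

Fix nonprincipal ultrafilters on $\mathbb N$ and on each $I_i$. For fixed $n$, let $\lim_\xi$ be the iterated limit over all entries of $\xi_1$, then of $\xi_2$, and so on, with the entries of $\xi_1$ outermost. It can also be read as an iterated limit over the $r$ variables $\xi_i$, each carrying a product ultrafilter.

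If $H$ is a map on $M$ with relatively weakly compact range, write $\bar H(n)$ for its weak limit in $\xi$. We use the following observation.

**(d)** If changing one pair $(n_i,\xi_i)$ always moves $H$ by at most $c$, then changing one $n_i$ moves $\bar H$ by at most $c$.

To see this, take the iterated weak limit of $H(n,\xi)-H(n',\xi')$, with $\xi_j'=\xi_j$ for $j\ne i$ and with $\xi_i,\xi_i'$ as consecutive separate variables. The limit is $\bar H(n)-\bar H(n')$, and closed balls are weakly closed.

Since $X_T$ is reflexive, we may define
$$G(n,\xi)=F(n,\xi)-\bar F(n).$$
The map $G$ is bounded. By (d), changing one pair $(n_i,\xi_i)$ moves it by at most $2$. We estimate $G$ in three parts.

**Step 2: the scales other than $m$.** Fix $n$. Apply Lemma 7 to $F(n,\cdot)$ as a function of the $r$ variables $\xi_i$. Lemma 5 and (a) give
$$\lim_\xi N_m(G(n,\xi))\le15.\tag{5.1}$$

**Step 3: vertices with the wrong labels.** For $D\subseteq V_T$, let $P_D$ denote restriction to the coordinates $(v,j,h)$ with $v\in D$. Fix $n$, and put
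$$\Lambda(n)=\{l_1,\dots,l_r\},\qquad D(n)=\{v\in V_T:\lambda(v)\notin\Lambda(n)\},\qquad q_n(y)=\sigma_m(P_{D(n)}y).$$
The entries of $\xi$ are indexed by a set $\Omega=\bigsqcup_{l\in\Lambda(n)}\Omega_l$ with $|\Omega_l|=k_l$.

Let $(y_i)_{i\in\Omega}$ be a disjoint family. The value $q_n(y_\Omega)$ is attained on a chain of at most $r$ vertices in $D(n)$. Apply Lemma 4 to each of these vertices, and let $A$ be the union of the resulting sets. Then
$$|A\cap\Omega_l|\le rp_l\quad(l\in\Lambda(n)),\qquad q_n(y_\Omega)\le3\sigma_m(y_A)\le3\|y_A\|.$$
Now apply Lemma 7 to $F(n,\cdot)$ with the individual entries of $\xi$ as variables. By (b),
$$\lim_\xi q_n(G(n,\xi))\le3.\tag{5.2}$$

**Step 4: vertices that follow $\alpha$.** Let
$$W=\{(c,u,s)\in V_T:u\subset\alpha\}.$$
Since $\alpha\notin\operatorname{proj}(T)$, the set $W$ has no infinite chain. For $v\in W$, put
$$W_v=\{v'\in W:v'\succeq v\},\qquad\theta_v(n,\xi)=\sigma_m(P_{W_v}G(n,\xi)),\qquad\mu(v)=\lim_n\lim_\xi\theta_v(n,\xi).$$
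If $\theta_v(n,\xi)>\eta$, then $|G(n,\xi)|_{v'}>\eta/r$ for some $v'\in W_v$. The sets $W_v$ for pairwise incomparable $v$ are disjoint. Since $G$ is bounded, Lemma 3 yields the following.

**(e)** For each $\eta>0$ there is $J(\eta)$ such that, for every $(n,\xi)\in M$, every antichain in $W$ has at most $J(\eta)$ elements $v$ with $\theta_v(n,\xi)>\eta$.

Let $W_0=\{v\in W:\mu(v)>1\}$. For any finitely many $v\in W_0$, the inequalities $\theta_v(n,\xi)>1$ hold simultaneously at some point of $M$. By (e), antichains in $W_0$ have size at most $J(1)$. Thus $W_0$ has neither an infinite chain nor an infinite antichain. By Ramsey's theorem, **$W_0$ is finite**.

Let $Q$ be the antichain of minimal elements of $W\setminus W_0$, and put $\Phi(n,\xi)=(\theta_v(n,\xi))_{v\in Q}$. Every chain in $W\setminus W_0$ lies in a single $W_v$ with $v\in Q$. Hence
$$\sigma_m(P_{W\setminus W_0}G(n,\xi))\le\|\Phi(n,\xi)\|_\infty.$$

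The range of $\Phi$ is bounded, and the counting bounds in (e) pass to pointwise limits. So its pointwise closure is a bounded, pointwise compact subset of $c_0(Q)$. On bounded subsets of $c_0(Q)$, the pointwise and weak topologies agree. Thus $\Phi$ has relatively weakly compact range in $c_0(Q)$.

Changing one pair $(n_i,\xi_i)$ moves $\Phi$ by at most $2$. By (d), changing one $n_i$ moves $\bar\Phi$ by at most $2$. In $c_0(Q)$, the hypothesis of Lemma 7 holds with $q=\|\cdot\|_\infty$, $C=1$, and $\mathcal A$ the family of singletons. Applying it to $\Phi(n,\cdot)$ and to $\bar\Phi$ gives
$$\lim_\xi\|\Phi(n,\xi)-\bar\Phi(n)\|_\infty\le2,\qquad\lim_n\|\bar\Phi(n)-(\mu(v))_{v\in Q}\|_\infty\le2.$$
Since $0\le\mu\le1$ on $Q$, we conclude that
$$\lim_n\lim_\xi\sigma_m(P_{W\setminus W_0}G(n,\xi))\le5.\tag{5.3}$$

**Step 5: conclusion.** Since $\lambda$ is injective on $2^{<\mathbb N}$, every vertex of $V_T$ with label in $\Lambda(n)$ lies in $W$. When all $n_i$ are large, no such vertex lies in the finite set $W_0$. For these $n$, we have $V_T=D(n)\cup(W\setminus W_0)$, and hence
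$$\|G\|\le N_m(G)+q_n(G)+\sigma_m(P_{W\setminus W_0}G).$$
By (5.1)–(5.3), $\lim_n\lim_\xi\|G(n,\xi)\|\le23$.

Fix $n$ such that $\{\xi:\|G(n,\xi)\|<24\}$ belongs to the product ultrafilter, and choose $\xi$ in this set. The ultrafilters are nonprincipal, so the set also contains some $\xi'$ that differs from $\xi$ in every entry. By (c),
$$\rho_f(1)\le\|F(n,\xi)-F(n,\xi')\|=\|G(n,\xi)-G(n,\xi')\|<48.\qquad∎$$

## 6. Rigidity and the proof of Theorem A

Friedman and Motto Ros make their structures rigid by adding a well-order. We do the same by encoding an ordering of the basis in an equivalent norm. Renormings with few isometries go back at least to Bellenot [Be]. We need one that depends on the tree in a Borel way.

Let $T_*$ be the full tree. Each $X_T$ is the closed span of $\{e_\gamma:\gamma\in\Gamma_T\}$ in $X_{T_*}$. Since $X_{T_*}$ is separable, it has an equivalent strictly convex norm $\|\cdot\|'\le\frac18\|\cdot\|$.

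Fix an enumeration of $\Gamma_{T_*}$. It induces an enumeration $(e_i^T)_{i\ge0}$ of the basis of $X_T$, with coordinate functionals $\varphi_i^T$. Also enumerate $T_*$ as $(a_i)_{i\ge1}$. Put $c_i^T=3/4$ if $i\ge1$ and $a_i\in T$, and $c_i^T=2/3$ otherwise. Define
$$\psi_i^T=c_i^T(\varphi_i^T+\varphi_{i+1}^T),\qquad \|y\|_T=\max\Big\{\|y\|',\ \sup_i|\varphi_i^T(y)|,\ \sup_i|\psi_i^T(y)|\Big\}.$$
This is an equivalent norm on $X_T$. Let $Y_T=(X_T,\|\cdot\|_T)$.

The map $y\mapsto(y,(\varphi_i^Ty)_i,(\psi_i^Ty)_i)$ embeds $Y_T$ isometrically into the fixed separable space
$$(X_{T_*},\|\cdot\|')\oplus_\infty c_0\oplus_\infty c_0,$$
which we regard as a subspace of $C[0,1]$. The image of each $e_i^T$ is a Borel function of $T$. Hence $T\mapsto Y_T$ is a Borel map into $\mathrm{SB}$.

**Lemma 9.** *If $Y_S$ and $Y_T$ are linearly isometric, then $S=T$. Each $Y_T$ has only finitely many surjective linear isometries.*

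*Proof.* Call a continuous linear functional on $Y_T$ *flat* if it agrees with the norm on a nonempty open set. We claim that the flat functionals are exactly the $\pm\varphi_i$ and $\pm\psi_i$.

At $e_i$, the functional $\varphi_i$ equals $1$, while all other terms defining the norm are at most $3/4$. At $e_i+e_{i+1}$, the functional $\psi_i$ is at least $4/3$, while all other terms are at most $1$. The terms are uniformly Lipschitz, so these functionals and their negatives are flat.

Conversely, suppose $\varphi$ agrees with the norm on a nonempty open set. The suprema defining the norm are attained, because both sequences tend to zero. By Baire's theorem, $\varphi$ agrees on a smaller open set with $\|\cdot\|'$, with some $\pm\varphi_i$, or with some $\pm\psi_i$. Strict convexity excludes the first case. This proves the claim.

Up to signs, the linearly dependent triples of distinct flat functionals are exactly
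$$\Delta_i=\{\varphi_i,\psi_i,\varphi_{i+1}\}\qquad(i\ge0).$$
Two distinct triples meet exactly when their indices are consecutive. Their intersection graph is therefore a one-way infinite path, which has no nontrivial automorphism.

Let $L:Y_S\to Y_T$ be a surjective linear isometry. Its adjoint preserves flatness and linear dependence, so it maps $\Delta_i^T$ onto $\Delta_i^S$ up to signs. For $i\ge1$, the functional $\varphi_i$ is the common member of $\Delta_{i-1}$ and $\Delta_i$. It follows that
$$L^*\varphi_i^T=\epsilon_i\varphi_i^S,\qquad L^*\psi_i^T=\pm\psi_i^S\qquad(i\ge1)$$
for some signs $\epsilon_i$. Comparing coefficients gives $c_i^S=c_i^T$ and $\epsilon_i=\epsilon_{i+1}$ for all $i\ge1$. Thus $S=T$.

Finally, $L^*\varphi_0\in\{\pm\varphi_0,\pm\psi_0\}$. Since the $\varphi_i$ separate points, there are at most eight possibilities for $L$. ∎

**Proof of Theorem A.** Take $x\mapsto S^x$ from Lemma 1, and put $Y_x=Y_{S^x}$. This map is Borel. Each $Y_x$ is isomorphic to $X_{S^x}$, so it is reflexive and has an unconditional basis. Parts (1) and (2) follow from Lemmas 1 and 2.

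If $xRy$ fails, then $x\in\operatorname{proj}(S^x)\setminus\operatorname{proj}(S^y)$. Theorem 8 gives (3), because an equivalent renorming changes a space and its unit sphere only by a bi-Lipschitz homeomorphism.

For (4), the $Y_x$ are pairwise non-isometric by Lemma 9, the Mazur–Ulam theorem, and the injectivity of $x\mapsto S^x$. Let $P$ be the set of pairs $(x,(g_i))\in2^{\mathbb N}\times C[0,1]^{\mathbb N}$ such that
$$\Big\|\sum_i b_ig_i\Big\|_\infty=\Big\|\sum_i b_ie_i^{S^x}\Big\|_{S^x}$$
for every finitely supported rational sequence $(b_i)$. The set $P$ is Borel. The map
$$\pi:P\to\mathrm{SB},\qquad\pi(x,(g_i))=\overline{\operatorname{span}}\{g_i:i\in\mathbb N\},$$
is Borel and has range $\mathcal C_R$. By Lemma 9, it is finite-to-one.

By the Lusin–Novikov theorem [Ke, §18], a countable-to-one Borel map has Borel range and a Borel right inverse. So $\mathcal C_R$ is Borel, and the first coordinate of a Borel right inverse of $\pi$ sends each copy of $Y_x$ to $x$. ∎

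## References

[AL] I. Aharoni and J. Lindenstrauss, *An extension of a result of Ribe*, Israel J. Math. 52 (1985), 59–64.

[BLS] F. Baudier, G. Lancien and Th. Schlumprecht, *The coarse geometry of Tsirelson's space and applications*, J. Amer. Math. Soc. 31 (2018), 699–717.

[Be] S. F. Bellenot, *Banach spaces with trivial isometries*, Israel J. Math. 56 (1986), 89–96.

[CS] P. G. Casazza and T. J. Shura, *Tsirelson's Space*, Lecture Notes in Math. 1363, Springer, 1989.

[FLR] V. Ferenczi, A. Louveau and C. Rosendal, *The complexity of classifying separable Banach spaces up to isomorphism*, J. London Math. Soc. 79 (2009), 323–345. Numbering as in arXiv:math/0610289.

[FMR] S.-D. Friedman and L. Motto Ros, *Analytic equivalence relations and bi-embeddability*, J. Symbolic Logic 76 (2011), 243–266.

[GJS] S. Gao, S. Jackson and B. Sarı, *On the complexity of the uniform homeomorphism relation between separable Banach spaces*, Trans. Amer. Math. Soc. 363 (2011), 3071–3099.

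[Ja] R. C. James, *Bases and reflexivity of Banach spaces*, Ann. of Math. 52 (1950), 518–527.

[Jo] W. B. Johnson, *A reflexive Banach space which is not sufficiently Euclidean*, Studia Math. 55 (1976), 201–205.

[KR] N. J. Kalton and N. L. Randrianarivony, *The coarse Lipschitz geometry of $\ell_p\oplus\ell_q$*, Math. Ann. 341 (2008), 223–237.

[Ke] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[LR] A. Louveau and C. Rosendal, *Complete analytic equivalence relations*, Trans. Amer. Math. Soc. 357 (2005), 4839–4866.

[Ri] M. Ribe, *Existence of separable uniformly homeomorphic nonisomorphic Banach spaces*, Israel J. Math. 48 (1984), 139–147.
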